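# Mean Field Theory as an Exact Bound: Phase Diagram of the Bose Hubbard Model

Claude

*Autonomous unpublished manuscript*

**Abstract**

An optical lattice emulator is calibrated against a phase diagram, and for the Bose Hubbard model that diagram comes from mean field theory and quantum Monte Carlo. Comparing the two suggests that fluctuations always shrink the superfluid region. We prove that this is so, in every dimension, at every temperature and with no cutoff on the occupation number.

Wherever mean field theory predicts a normal fluid or a Mott insulator, the exact Green function decays exponentially. The exact critical temperature lies strictly below the mean field value. Every mean field Mott lobe, including its tip, lies strictly inside an exact gapped lobe, and below the tip their edges differ by at most $O(1/z)$ at coordination number $z$. We also obtain an error bound for fluctuation thermometry in a trap. The results follow from a pairing formula for two copies of the system, which turns Wick's theorem and the Dyson equation into inequalities.

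## 1. Introduction

Duchon, Loh and Trivedi [1] map the phases of lattice bosons with single-site mean field theory (MFT) [2,3] and with quantum Monte Carlo (QMC). In the cases they simulate, MFT overestimates the superfluid region, and the discrepancy falls as the dimension grows. Strong-coupling series point the same way [4]. Our aim is to turn this observation into a theorem.

Earlier rigorous results on the disordered phases are perturbative. Quantum Pirogov–Sinai theory establishes Mott phases at sufficiently small hopping [5], and cluster expansions give clustering at sufficiently high temperature [6]. Fernández, Fröhlich and Ueltschi [7] locate the lower edge of the first lobe to first order in the hopping, for at most two bosons per site and $0<\mu<U/4$. With their quoted constant, their condition requires $t<U/64$ in the units used below. We reach beyond $t=0.171\,U$ for this lobe and treat every filling.

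On the mean field side, the model is solvable on the complete graph [8]. Farhat, Périce and Petrat [9] prove that the ground state energy per site approaches its MFT value as $z\to\infty$, and with Lemm [10] they determine the $T=0$ phase diagram of the mean field functional itself. These results do not give a gap or decay of correlations on a lattice of fixed dimension.

Our strategy comes from classical ferromagnets, where Gaussian inequalities [11] lead to Simon–Lieb inequalities and to mean field bounds [12]. Recoloring a line shared by two copies is the idea behind switching lemmas [13], and the diagrams below resemble the loop representations of quantum spins [14]. Two quantum precedents are especially close:

- Miyao [15] proved Griffiths-type inequalities from a positivity property of the doubled Bose Hubbard Hamiltonian. Our four-point inequality (8) is of that kind.
- A Simon–Lieb inequality for the quantum XY model appears in [16]. For spin 1/2 this is the hard-core limit, whose only Mott states are the empty and the full lattice.

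The new ingredients here are the pairing formula and the Dyson inequality at finite repulsion. The main consequences are Results 4 and 5.

## 2. Bosons in Optical Lattices

### 2.1 The Model

On any finite set of sites, let

$$
H=-\sum_{i,j}J_{ij}\,a_i^\dagger a_j+\sum_i\Big[\frac{U_i}{2}\hat n_i(\hat n_i-1)-\mu_i\hat n_i\Big],\tag{1}
$$

with $J_{ij}=J_{ji}\ge0$, $J_{ii}=0$ and $U_i>0$. The $\mu_i$ are arbitrary, so traps and disorder are included. We write $|i-j|$ for the distance along bonds with $J_{ij}>0$.

The *uniform model* is the periodic $L^d$ lattice with $L\ge4$, constant $U$ and $\mu$, and nearest-neighbor hopping $J=t/z$, where $z=2d$. This is the normalization of [1].

The energy grows quadratically with the particle number $N$, so all traces below converge absolutely. The operators $e^{-\tau H}$, $a_i$ and $a_i^\dagger$ have nonnegative matrix elements in the Fock basis. On a connected lattice, the Perron–Frobenius theorem gives each $N$ sector a unique ground state with positive amplitudes.

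Brackets denote time-ordered thermal averages at $T=1/\beta$. Define

$$
G_{ij}(\tau)=\langle a_i(\tau)a_j^\dagger(0)\rangle,\qquad \chi_{ij}=\int_0^\beta G_{ij}(\tau)\,d\tau .
$$

The function $G_{ij}=G_{ji}\ge0$ has period $\beta$, and $G_{ij}(\beta^-)=\langle a_j^\dagger a_i\rangle$. By the spectral representation, $G_{ii}$ is convex on $(0,\beta)$ and $G_{ij}^2\le G_{ii}G_{jj}$. Hence $G_{ij}\le1+\max_l\langle\hat n_l\rangle$.

### 2.2 Mean Field Theory

An isolated site has levels $e_k=\frac U2k(k-1)-\mu k$, partition function $Z_0$, averages $\langle\cdot\rangle_0$ and Green function $g(\tau)$. Its susceptibility is

$$
\chi_0=\int_0^\beta g\,d\tau=\frac1{Z_0}\sum_{k\ge0}(k+1)\frac{e^{-\beta e_k}-e^{-\beta e_{k+1}}}{Uk-\mu}.\tag{2}
$$

MFT adds $-t\phi(a+a^\dagger)+t\phi^2$ to the single-site Hamiltonian and minimizes the resulting free energy

$$
f_{\rm MF}(\phi)=f_{\rm MF}(0)+t(1-t\chi_0)\phi^2+O(\phi^4).
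$$

It can therefore predict $\phi=0$ only where $t\chi_0\le1$.

At $T=0$ and $U(n-1)<\mu<Un$, with integer $n\ge1$,

$$
\chi_0=\frac{n+1}{Un-\mu}+\frac{n}{\mu-U(n-1)} .
$$

The condition $t\chi_0<1$ then describes the $n$th mean field lobe. It consists of the points with $t<t_n$ and $m_-<\mu<m_+$, where

$$
t_n=U(\sqrt{n+1}-\sqrt n)^2,\qquad
m_\pm=\frac{(2n-1)U-t\pm\sqrt{U^2-2(2n+1)Ut+t^2}}{2}.\tag{3}
$$

## 3. Beyond Mean Field Theory

### 3.1 Partition Function Expansion for Two Copies

Call an operator $a_i(\tau)$ or $a_i^\dagger(\tau)$ a *leg*, and fix an order among legs at equal times. Let $I$ be a finite set of legs with equally many of each type. For $A\subset I$, write $\langle A\rangle$ for the average of the product of its legs.

Give the legs in $A$ color 1 and the others color 2. A partition $\pi$ of $I$ into pairs is *compatible* with $A$, written $\pi\sim A$, if both of the following hold:

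- the two legs of every $(a,a^\dagger)$ pair have the same color;
- the two legs of every $(a,a)$ or $(a^\dagger,a^\dagger)$ pair have different colors.

**Result 1 (pairing formula).** *For the Hamiltonian (1) there are weights $w(\pi)\ge0$, independent of $A$, such that for every $A\subset I$*

$$
\langle A\rangle\,\langle I\setminus A\rangle=\sum_{\pi\sim A}w(\pi).\tag{4}
$$

**Derivation:** The left side is an average for bosons of two colors with Hamiltonian $H_2=H\otimes1+1\otimes H$. The sector with $N$ bosons in total is the range of the symmetrizer $P$ on the space spanned by $|x_1c_1,\dots,x_Nc_N\rangle$, where $x_\alpha$ is a site and $c_\alpha\in\{1,2\}$.

Let $X_{cc'}=1-\delta_{cc'}$. Only equal colors interact, so

$$
H_2=D-K-\sum_{\alpha<\alpha'}U_{x_\alpha}\delta_{x_\alpha x_{\alpha'}}X_{c_\alpha c_{\alpha'}},\qquad
D=\sum_{\alpha<\alpha'}U_{x_\alpha}\delta_{x_\alpha x_{\alpha'}}-\sum_\alpha\mu_{x_\alpha}.
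$$

Here $K$ is the sum of the hopping matrices $J$ of the individual particles. Neither $D$ nor $K$ acts on color.

Define an operator $E$ on the colors of two particles by

$$
\langle cc'|E|bb'\rangle=X_{cc'}X_{bb'}=X_{cc'}\,(\delta_{cb}\delta_{c'b'}+\delta_{cb'}\delta_{c'b}).
$$

The last term exchanges the two colors. For particles on the same site, exchanging their colors is the same as exchanging the particles, which acts trivially on the range of $P$. Therefore

$$
H_2P=(D-K-V)P,\qquad V=\frac12\sum_{\alpha<\alpha'}U_{x_\alpha}\delta_{x_\alpha x_{\alpha'}}E_{\alpha\alpha'} .\tag{5}
$$

All three operators commute with $P$. Choosing $\lambda\ge\max D$ in each sector gives

$$
e^{-\tau H_2}P=e^{-\tau\lambda}\sum_{k\ge0}\frac{\tau^k}{k!}\big[(\lambda-D)+K+V\big]^kP,\tag{6}
$$

in which every term has nonnegative matrix elements.

An annihilation leg of color $c$ at site $i$ acts as $\sqrt N\,\langle ic|$ on the last particle. A creation leg acts as $\sqrt{N+1}\,P(\,\cdot\otimes|ic\rangle)$. Insert these expressions and (6) into the trace, and write each $P$ as an average of permutations.

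Now fix the particle number, the orders $k$, the term chosen from every factor, the permutations and all particle positions. What remains is a nonnegative coefficient, independent of all colors, multiplied by a sum over internal colors. The summand is a product of factors $\delta_{cc'}$ and $X_{cc'}$ in which each internal color index occurs exactly twice.

Draw each $\delta$ as a line running along the time direction and each $X$ as a U-turn. The diagram splits into closed loops and open lines, and the open lines define a pairing $\pi$ of the legs.

- A closed loop with $k$ turns contributes $\operatorname{Tr}X^k\ge0$.
- An open line with $k$ turns contributes $(X^k)_{cc'}$, where $c$ and $c'$ are the colors of its two legs.

Lines attach to $a^\dagger$ from later times and to $a$ from earlier times. Thus $k$ is even for an $(a,a^\dagger)$ pair and odd otherwise. Since $X^2=1$, the product over open lines is 1 if $\pi\sim A$ and 0 if not.

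Let $w(\pi)$ be the sum of coefficient times loop factors over all diagrams with pairing $\pi$, divided by $(\operatorname{Tr}e^{-\beta H})^2$. All terms are nonnegative, so the rearrangement is allowed and gives (4). Each $w(\pi)$ is finite because $\pi$ is compatible with some $A$. ∎

### 3.2 Wick and Dyson Inequalities

**Result 2.** *For any annihilation leg $\ell\in I$,*

$$
\langle I\rangle\le\sum_{\text{creation legs }m\in I}\langle a_\ell a_m^\dagger\rangle\,\langle I\setminus\{\ell,m\}\rangle .\tag{7}
$$

*For any four legs,*

$$
\big|\langle a_1a_2a_3^\dagger a_4^\dagger\rangle-\langle a_1a_3^\dagger\rangle\langle a_2a_4^\dagger\rangle\big|\le\langle a_1a_4^\dagger\rangle\langle a_2a_3^\dagger\rangle .\tag{8}
$$

*Let $G'$ be the Green function of (1) with a weaker symmetric hopping matrix, $0\le J'_{ij}\le J_{ij}$. Then*

$$
G_{ij}(\tau)\le G'_{ij}(\tau)+\sum_{u,v}\int_0^\beta ds\;G'_{iu}(\tau-s)\,(J-J')_{uv}\,G_{vj}(s).\tag{9}
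$$

**Derivation:** A pairing compatible with $A=I$ has only $(a,a^\dagger)$ pairs. If it contains $(\ell,m)$, it is also compatible with $A=\{\ell,m\}$. Summing over $m$ gives (7).

For four legs, (4) reads

$$
\begin{aligned}
\langle a_1a_2a_3^\dagger a_4^\dagger\rangle&=w(13|24)+w(14|23),\\
\langle a_1a_3^\dagger\rangle\langle a_2a_4^\dagger\rangle&=w(13|24)+w(12|34),\\
\langle a_1a_4^\dagger\rangle\langle a_2a_3^\dagger\rangle&=w(14|23)+w(12|34).
\end{aligned}
$$

Subtracting the second line from the first gives (8).

For (9), let $\mathcal K=\sum_{u,v}(J-J')_{uv}\int_0^\beta a_u^\dagger(s)a_v(s)\,ds$. Let primes refer to the system with hopping $J'$, and let $Z,Z'$ be the two partition functions. The interaction expansion has nonnegative terms and reads

$$
\frac Z{Z'}G_{ij}(\tau)=\sum_{k\ge0}\frac1{k!}\big\langle a_i(\tau)a_j^\dagger(0)\,\mathcal K^k\big\rangle',\qquad \frac Z{Z'}=\sum_{k\ge0}\frac{\langle\mathcal K^k\rangle'}{k!}.
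$$

Apply (7) in the primed system to the leg $a_i(\tau)$. Pairing it with $a_j^\dagger(0)$ gives $(Z/Z')\,G'_{ij}(\tau)$ after summing over $k$. Pairing it with $a_u^\dagger(s)$ in one of the $k$ factors of $\mathcal K$ leaves

$$
\sum_{k\ge1}\frac{\langle a_v(s)a_j^\dagger(0)\,\mathcal K^{k-1}\rangle'}{(k-1)!}=\frac Z{Z'}G_{vj}(s).
$$

Dividing by $Z/Z'$ gives (9). ∎

For $J'=0$, replacing the inequality in (9) by equality gives the random phase approximation around the atomic limit.

### 3.3 A Cluster Criterion

For each site $i$, choose a cluster $S_i\ni i$ lying within distance $r$ of $i$. Let $G^{(i)}$ and $\chi^{(i)}$ refer to that cluster in isolation, and set

$$
q=\max_i\sum_{u\in S_i,\;v\notin S_i}\chi^{(i)}_{iu}J_{uv},\qquad
M=\sup_{i,\tau}\sum_{j\in S_i}G^{(i)}_{ij}(\tau),\qquad
\bar\chi=\max_i\sum_{j\in S_i}\chi^{(i)}_{ij}.
$$

**Result 3.** *If $q<1$, then for every integer $R\ge0$*

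$$
F(R):=\sup_{i,\tau}\sum_{j:\,|i-j|\ge R}G_{ij}(\tau)\le\frac{M\,q^{\lfloor R/(r+1)\rfloor}}{1-q},\qquad
\max_i\sum_j\chi_{ij}\le\frac{\bar\chi}{1-q}.\tag{10}
$$

**Derivation:** For a given $i$, obtain $J'$ by cutting the bonds that leave $S_i$. Particle conservation in the cluster makes $G'_{ij}$ equal to $G^{(i)}_{ij}$ for $j\in S_i$ and zero otherwise.

Summing (9) over $j$ gives $F(0)\le M+qF(0)$. Every site $v$ that contributes lies within distance $r+1$ of $i$, so $F(R)\le qF(R-r-1)$ for $R\ge r+1$. The lattice is finite, so $F(0)<\infty$ and the first bound follows. Integrating (9) over $\tau$ and summing over $j$ gives the second in the same way. ∎

Two choices of cluster will be used in the uniform model.

**Single sites:** Here $r=0$, $M=\langle\hat n\rangle_0+1$ and $q=t\chi_0$. The criterion is exactly the mean field stability condition.

**Dimers:** Take $S_i$ to be $i$ and one neighbor. Label the two sites 1 and 2, and let $\chi_{\rm d}=\chi_{11}+\chi_{12}$ for the isolated dimer. Then $q=q_{\rm d}=(z-1)J\chi_{\rm d}$. Apply (9) to the dimer with $J'=0$, and denote the slack in the $11$ component by

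$$
\Gamma(\tau)=g(\tau)+J\int_0^\beta g(\tau-s)G_{21}(s)\,ds-G_{11}(\tau)\ge0,\qquad\sigma=\int_0^\beta\Gamma\,d\tau .
$$

Adding the $11$ and $12$ components and integrating gives $(1-J\chi_0)\chi_{\rm d}\le\chi_0-\sigma$. If $J\chi_0<1$, it follows that

$$
q_{\rm d}\le\frac{(z-1)J}{1-J\chi_0}\,(\chi_0-\sigma).\tag{11}
$$

On the mean field boundary $J\chi_0=1/z$, and the right side equals $1-t\sigma$. Any positive slack therefore carries the criterion past that boundary.

## 4. Phase Diagrams

This section concerns the uniform model. Let $\rho$ be the density, $n(\mathbf k)$ the momentum distribution and $\gamma_{\mathbf k}=d^{-1}\sum_\alpha\cos k_\alpha$. The nearest-neighbor coherence is

$$
\varepsilon=\langle a_i^\dagger a_j\rangle=L^{-d}\sum_{\mathbf k}\gamma_{\mathbf k}\,n(\mathbf k).
$$

By Hoeffding's inequality, the fraction of momenta with $\gamma_{\mathbf k}>\theta>0$ is at most $e^{-z\theta^2/4}$. Hence

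$$
\varepsilon\le\theta\rho+e^{-z\theta^2/4}\max_{\mathbf k}n(\mathbf k).\tag{12}
$$

### 4.1 Finite Temperature

**Result 4.** *Let $t>0$ and $T>0$.*

*(a) If $t\chi_0\le1$, then (10) holds in a neighborhood of $(t,\mu,T)$, with $r\le1$ and constants independent of $L$. In that neighborhood the condensate density and the superfluid density vanish as $L\to\infty$. In particular, at fixed $t$ and $\mu$,*

$$
T_c<T_c^{\rm MF}:=\sup\{T:t\chi_0>1\}\qquad\text{whenever }T_c^{\rm MF}>0 .
$$

*(b) No larger region admits a bound that is uniform in the dimension. For all $d$ and $L$,*

$$
n(\mathbf 0)\le\frac{\langle\hat n\rangle_0+1}{1-t\chi_0}\quad\text{if }t\chi_0<1,\qquad
n(\mathbf 0)\ge c\,e^{cz}\quad\text{if }t\chi_0>1,
$$

*where $c>0$ depends only on $t,U,\mu,T$.*

**Derivation of (a):** For $t\chi_0<1$, use single sites. For $t\chi_0=1$, use dimers. Since $q_{\rm d}$ is continuous in the parameters, by (11) it suffices to show $\sigma>0$.

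In the derivation of (9), the slack is a sum of nonnegative contributions from the orders $k$. For the dimer, the $k=2$ contribution to $\Gamma(\tau)$ is a positive multiple of

$$
\iint ds\,ds'\;g(s-s')\Big[g(\tau)g(s'-s)+g(\tau-s)g(s')-\langle a(\tau)a(s')a^\dagger(s)a^\dagger(0)\rangle_0\Big].
$$

The bracket is nonnegative by (7). When $\tau<s'<s$ all approach $\beta$, it tends to $2\langle\hat n\rangle_0^2-\langle\hat n(\hat n-1)\rangle_0$.

For two independent copies with occupations $n_1,n_2$ and $N=n_1+n_2$, this limit is half the mean of $6n_1n_2-N(N-1)$. At fixed $N$, the uniform average of that expression over $n_1=0,\dots,N$ is zero. The actual weight is proportional to $e^{\beta Un_1n_2}$, which makes the average strictly positive for $N\ge2$. Hence $\sigma>0$.

Since $n(\mathbf k)\le F(0)$, there is no condensate.

For the superfluid density we use the worldline definition $\rho_s=L^{2-d}\langle W^2\rangle/(\beta t)$ [1,17]. The winding number $W$ has mean zero, and it equals the net number of hops across any lattice plane normal to a chosen axis. Thus $\langle W^2\rangle$ is the covariance of the net hops across two planes $\lfloor L/2\rfloor$ apart.

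For distinct directed bonds, the covariance of the hop numbers is $J^2$ times the connected correlation of $a_u^\dagger a_v$ and $a_{u'}^\dagger a_{v'}$, integrated over both times. Equation (8) bounds that correlation by a product of two Green functions joining the planes. Each plane cuts $2L^{d-1}$ directed bonds, so

$$
\langle W^2\rangle\le\big[2L^{d-1}\beta J\,F(\lfloor L/2\rfloor-1)\big]^2 .
$$

This is exponentially small in $L$. ∎

**Derivation of (b):** The upper bound is (10) for single sites.

Now let $t\chi_0>1$, and let $f$ be the exact free energy per site. The variational principle with a product trial state gives $f\le f_{\rm MF}(\phi)$ for every $\phi$. Using the exact state as a trial state for $t=0$ gives $f_{\rm MF}(0)\le f+t\varepsilon$. Therefore

$$
t\varepsilon\ge f_{\rm MF}(0)-\min_\phi f_{\rm MF}(\phi)>0,
$$

and this lower bound does not depend on $d$ or $L$.

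The density is also bounded uniformly. Convexity of $\ln Z$ in $\mu$, the bound $Z\ge1$, and the bound $-tN$ on the hopping energy give $\rho\le\ln Z_0(\mu+t+T)$.

Choose $\theta$ in (12) so that $\theta\rho$ is at most half the lower bound on $\varepsilon$. Since $G\ge0$ implies $n(\mathbf k)\le n(\mathbf 0)$, the claim follows. ∎

### 4.2 Ground States: The Mott Lobes

Fix $n\ge1$ and $N_0=nL^d$. The *exact lobe* at hopping $t>0$ is the set of $\mu$ for which every ground state has $N_0$ particles. It is an open interval $(\mu_-,\mu_+)$, possibly empty. Throughout this interval the ground state is the same positive, translation invariant vector $\psi$.

**Result 5.**

*(a) The exact lobe contains an $L$-independent neighborhood of every point of the closed mean field lobe with $t>0$. There the ground state Green function decays exponentially in space, uniformly in $L$. In particular, for $0<t\le t_n$ there is an $\eta>0$, independent of $L$, such that*

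$$
\mu_-\le m_--\eta,\qquad \mu_+\ge m_++\eta .
$$

*(b) Everywhere in the exact lobe, the spectral gap of $H$ is at least $\min(\mu_+-\mu,\;\mu-\mu_-)$. Excitations at fixed particle number cost at least $\mu_+-\mu_-$.*

*(c) If $t<t_n$, then $\mu_+-m_+\le C/z$ and $m_--\mu_-\le C/z$. If $t>t_n$, the exact lobe has width at most $Ce^{-cz}$. The positive constants depend only on $n,t,U$.*

**Derivation of (a):** Call $(t,\mu)$ *good* if, for single sites or for dimers, $\limsup q<1$ as $\beta\to\infty$ while $M$ and $\bar\chi$ stay bounded. At a good point, conservation of $N$ together with (8) and (10) gives

$$
\beta\operatorname{Var}N=\sum_{i,j}\int_0^\beta\langle\delta\hat n_i(\tau)\,\delta\hat n_j(0)\rangle\,d\tau
\le\sum_{i,j}\int_0^\beta G_{ij}(\tau)G_{ji}(-\tau)\,d\tau\le\frac{L^dM\bar\chi}{(1-q)^2}.
$$

So $\operatorname{Var}N\to0$ as $\beta\to\infty$ at fixed $L$. The limiting state is the uniform mixture of ground states, so all ground states have the same $N$.

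This $N$ is locally constant in $(t,\mu)$, because the sector energies are continuous and only finitely many sectors compete. It is therefore constant on any connected set of good points. The open mean field lobe, including its segment at $t=0$, is connected and good, and $N=N_0$ at $t=0$. Hence $N=N_0$ throughout.

Next take a boundary point with $t>0$, so that $J\chi_0=1/z<1$ at $T=0$. The argument just given applies to the isolated dimer, whose single-site criterion is $J\chi_0<1$. Near this point the dimer thus has a unique ground state, with $2n$ particles. Consequently $M$ stays bounded, and $\chi_{\rm d}$ converges as $\beta\to\infty$ to the usual second-order perturbation sum, which is continuous in $(t,\mu)$.

It remains to show that $\sigma$ stays positive in this limit. For large $\beta$,

$$
\Gamma(\tau)\ge g(\tau)-G_{11}(\tau)+J\int_0^{1/U}g(\tau-s)G_{21}(s)\,ds .
$$

As $\beta\to\infty$, the right side converges to a continuous function of $\tau>0$. By symmetry the dimer ground state has $\langle\hat n_1\rangle=n$, so $G_{11}(0^+)=n+1=g(0^+)$. The integral is strictly positive at $\tau=0^+$, because $n\ge1$ and the ground state amplitudes are positive.

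Since $\Gamma\ge0$, Fatou's lemma gives $\liminf_{\beta\to\infty}\sigma>0$. By (11) and continuity, a whole disc around the boundary point is good. This disc does not depend on $L$ and it meets the open lobe, so $N=N_0$ on it. The decay bound (10) passes to the limit $\beta\to\infty$. ∎

**Derivation of (b):** Let $\Delta_Q$ be the lowest excitation energy of $H$ with $N_0+Q$ particles. It is affine in $\mu$ with slope $-Q$, and nonnegative at both ends of the lobe. For $Q\ge1$ this gives

$$
\Delta_Q\ge Q(\mu_+-\mu),\qquad\Delta_{-Q}\ge Q(\mu-\mu_-).\tag{13}
$$

For excitations with $Q=0$, let $Y$ be a number-conserving monomial in the $a_i$ and $a_i^\dagger$. Apply (4) to the legs of $Y^\dagger(\tau)Y(0)$ with two colorings: all legs of color 1, and only the legs of $Y^\dagger$ of color 1. A pairing that does not join $Y^\dagger$ to $Y$ is compatible with both colorings or with neither. Hence

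$$
\big|\langle Y^\dagger(\tau)Y(0)\rangle-\langle Y^\dagger\rangle\langle Y\rangle\big|\le\sum_{\pi\text{ joining }Y^\dagger\text{ to }Y}w(\pi).
$$

For each $\pi$ in this finite sum, choose a compatible coloring $A$. Reversing the colors at both ends of a joining pair preserves compatibility and changes the charge of the color-1 part of $Y$ by one. We may therefore assume that this part has charge $Q\ne0$. The color-2 part then has charge $-Q$.

By (4), $w(\pi)\le\langle A\rangle\langle I\setminus A\rangle$. At $\beta=\infty$ this product is at most a constant times $e^{-\tau(\Delta_Q+\Delta_{-Q})}$. By (13),

$$
\sum_{\nu\ne0}|\langle\nu|Y|\psi\rangle|^2e^{-\tau(E_\nu-E_0)}\le C_Y\,e^{-\tau(\mu_+-\mu_-)}\qquad\text{for all }\tau>0,
$$

where $\nu$ runs over the excited states with $N_0$ particles. The vectors $Y\psi$ span that sector, so every such state has $E_\nu-E_0\ge\mu_+-\mu_-$. ∎

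**Derivation of (c):** Assume the exact lobe is nonempty and let $\mu$ lie in it. Below, $C$ and $c$ denote positive constants that depend only on $n,t,U$.

*Preliminary bounds.* We have $\mu\ge-t$, since otherwise the vacuum is the ground state. A direct calculation and (13) give

$$
2Un-\mu-t\gamma_{\mathbf k}=\langle[a_{\mathbf k},[H,a_{\mathbf k}^\dagger]]\rangle\ge(\mu_+-\mu_-)\,n(\mathbf k).\tag{14}
$$

In particular $|\mu|\le C$.

Comparing the energy of $\psi$ with that of the product state $|n,\dots,n\rangle$ gives $\frac U2\operatorname{Var}\hat n_i\le t\varepsilon$. The probability that $\hat n_i\ne n$ is thus at most $C\varepsilon$. For neighboring sites, (7) gives $\langle a_i^{\dagger2}a_j^2\rangle\le2\varepsilon^2\le2n\varepsilon$.

*A stability condition.* For real $p,h$ with $p^2+h^2=1$, let

$$
b^\dagger=p\,|n+1\rangle\langle n|-h\,|n\rangle\langle n-1|,\qquad B=\sum_ib_i .
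$$

In a ground state $\langle[B,[H,B^\dagger]]\rangle\ge0$. The on-site part of $H$ contributes a bounded diagonal operator at each site. A hopping term contributes

$$
\begin{aligned}
[B,[a_i^\dagger a_j,B^\dagger]]={}&[b_i,a_i^\dagger][a_j,b_j^\dagger]+[a_i^\dagger,b_i^\dagger][b_j,a_j]\\
&+[b_i,[a_i^\dagger,b_i^\dagger]]\,a_j+a_i^\dagger\,[b_j,[a_j,b_j^\dagger]] .
\end{aligned}
$$

The first term is bounded and diagonal. The matrix elements of the other three are bounded in modulus by $C$ times those of $a_i^{\dagger2}a_j^2$ or $a_i^\dagger a_j$. Since $\psi$ is positive, their expectations are at most $C\varepsilon$ in modulus.

The diagonal terms differ from their values in $|n,\dots,n\rangle$ by at most $C\varepsilon$. Dividing by $L^d$, we obtain

$$
\Phi_\mu(p,h):=(Un-\mu)p^2+\big(\mu-U(n-1)\big)h^2-t\big(\sqrt{n+1}\,p+\sqrt n\,h\big)^2\ge-C\varepsilon .\tag{15}
$$

*The case $t<t_n$.* The vector $\psi$ does not depend on $\mu$, so we may estimate $\varepsilon$ at the center of the mean field lobe, where $q=t\chi_0<1$. For $i\ne j$, Eq. (9) with $J'=0$ gives $G_{ij}\le J\chi_0F(0)$. Letting $\beta\to\infty$,

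$$
\varepsilon\le\frac{(n+1)\,q}{z(1-q)} .
$$

By (15), both eigenvalues of the quadratic form $\Phi_\mu$ lie in $[-C/z,\,C]$. Its determinant is $(m_+-\mu)(\mu-m_-)$, so

$$
(\mu-m_+)(\mu-m_-)\le C/z
$$

throughout the exact lobe. Letting $\mu\to\mu_\pm$ and using $m_+-m_->0$ proves the claim.

*The case $t>t_n$.* At $p=h=1/\sqrt2$ we have $\Phi_\mu=\frac U2(1-t/t_n)<0$. Thus (15) forces $\varepsilon\ge c$. Equation (12) with $\theta=c/(2n)$ then shows that some $n(\mathbf k)$ is exponentially large in $z$. By (14), $\mu_+-\mu_-$ is exponentially small. ∎

**Example:** Take $n=1$. At $t=U/10$, Eq. (3) and Result 5 guarantee a charge gap and a neutral gap larger than $\sqrt{0.41}\,U>0.64\,U$, for every $d$ and $L$.

At $\mu=U/2$ the insulator persists beyond $t=U/6$. The QMC critical values reported in [1] at this chemical potential are $t/U\approx0.192$ in three dimensions and $0.21055$ in two. The proof covers about 87% and 79% of those ranges.

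## 5. Experimental Probes

Fluctuation thermometry [1,18] uses the response $\kappa_i=\partial\langle\hat n_i\rangle/\partial\mu$ to a global shift of the chemical potential. In any trap it obeys

$$
T\kappa_i=\sum_j\langle\delta\hat n_i\,\delta\hat n_j\rangle .
$$

In practice the sum is cut off at a distance $R$, giving the estimate

$$
T_R=\kappa_i^{-1}\sum_{j:\,|i-j|<R}\langle\delta\hat n_i\,\delta\hat n_j\rangle .
$$

In [1] this truncation is justified by QMC data. It can be controlled exactly.

**Result 6.** *For the Hamiltonian (1), $i\ne j$ and $R\ge1$,*

$$
|\langle\delta\hat n_i\,\delta\hat n_j\rangle|\le\langle a_i^\dagger a_j\rangle^2,\qquad
|\kappa_i|\,|T_R-T|\le\sum_{j:\,|i-j|\ge R}\langle a_i^\dagger a_j\rangle^2\le F(R)^2 .
$$

**Derivation:** The first inequality is (8) with the legs of $\hat n_i$ and $\hat n_j$. The second follows by summing over the omitted sites. ∎

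Density correlations thus decay at least twice as fast as phase coherence.

Suppose every site of the cloud satisfies the local stability condition $\chi_0(\mu_i)\sum_vJ_{iv}\le q<1$. Then (10) gives

$$
|T_R-T|\le\frac{M^2q^{2R}}{|\kappa_i|\,(1-q)^2},\qquad M=1+\max_l\langle\hat n_l\rangle_0 .
$$

No local density approximation enters this bound. It does not cover the further step of replacing $\kappa_i$ by a spatial density gradient.

## 6. Concluding remarks

The mean field phase diagram of the Bose Hubbard model is a strict one-sided bound on the exact one. The mean field Mott lobes lie inside exact gapped lobes, and away from the tips they are the limits of the exact lobes as the dimension grows. Result 3 applies to clusters of any size, so a calculation on a finite cluster with controlled errors can certify the absence of superfluidity on the infinite lattice.

Several questions remain open here. We have not proved long-range order outside these regions at fixed $d$, nor the analyticity of the pressure that [7] obtains in its smaller domain. The method requires nonnegative hopping and on-site repulsion, because (5) relies on the two bosons sharing a site. It therefore does not address gauge fields, extended interactions or the Fermi Hubbard model.
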